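\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{{\rm i}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\Sn}{\Sigma_{\rm ns}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rema}{Remark}
\numberwithin{equation}{section}

\begin{document}

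\title[The optimal gap below ballistic transport]{The Optimal Gap below Ballistic Transport for One-Frequency Schr\"odinger Operators at Every Irrational Frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the non-averaged lower transport exponent $\beta_u^-(p)$ of the equation
$$\ii\frac{d}{dt}u_n=-(u_{n+1}+u_{n-1})+V(\theta+n\alpha)u_n,\quad n\in\Z,$$
where $\alpha$ is any irrational number and $V$ is any real analytic function on $\T$. Zhang and Zhao proved that purely absolutely continuous spectrum implies $\beta_u^-(p)=1$ for all well localized initial states. We prove the converse, with a gap. For almost every $\theta$, the singular subspace is the closure of the set of rapidly decaying states for which
$$\beta_u^-(p)\le\max\Big(\frac12,\ \frac{p}{p+1}\Big).$$
For $p\geq1$ the bound is attained by the critical almost Mathieu operator, at a dense set of frequencies.
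\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

Let $\alpha\in\R\setminus\Q$, let $V\in C^\omega(\T,\R)$ with $\T=\R/\Z$, and let
$$(L_\theta u)_n=-(u_{n+1}+u_{n-1})+V(\theta+n\alpha)u_n,\quad n\in\Z .$$
The spreading of $u(t)=e^{-\ii tL_\theta}u$ is measured by its moments and transport exponents,
$$\lan u\ran_p^2:=\sum_{n\in\Z}(|n|^p+1)|u_n|^2,\qquad
\beta_u^-(p):=\liminf_{t\to\infty}\frac{2\log\lan u(t)\ran_p}{p\log t},\qquad p>0.$$
The exponent $\beta_u^+(p)$ is the corresponding upper limit, and we put $\beta^\pm_0(p)=-\infty$. Let $\cW^\infty$ be the space of all $u$ with $\lan u\ran_p<\infty$ for every $p$. Let $\cH_{\rm s}(\theta)$ be the singular subspace of $L_\theta$, that is, the orthogonal complement of the absolutely continuous (a.c.) subspace.

It is now well understood that a.c.\ spectrum produces ballistic motion. The time-averaged statement is the Guarneri--Combes--Last theorem \cite{Last96}. Results without averaging were obtained for periodic operators in \cite{AsK,DLY} and for reducible quasi-periodic ones in \cite{Zhao,GK}. Zhang and Zhao \cite{ZZ} treated every irrational frequency. They showed that if $L_\theta$ is purely a.c.\ for a.e.\ $\theta$, then $\beta_u^\pm(p)=1$ for a.e.\ $\theta$ and all $u\in\cW^\infty\setminus\{0\}$. Recently Chen and Li \cite{CL} proved $\lan u(t)\ran_p^2\asymp t^p$ for every bounded potential and every localized state with an a.c.\ component.

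This paper is about the opposite implication: do ballistic exponents force absolute continuity? For $\beta^+$ they do not, because of Last's Liouville examples \cite{Last96}. For $\beta^-$ the question is governed by Avila's division of the spectrum into subcritical, critical and supercritical energies \cite{A1}. Subcritical energies carry a.c.\ spectrum. If the Lyapunov exponent is uniformly positive, the lower exponents vanish, by Damanik--Tcheremchantsev \cite{DT} and Jitomirskaya--Mavi \cite{JMa}. The difficulty lies at and near the critical energies. The quantitative results that we know in the literature concern the almost Mathieu operator and the extended Harper model. They include Last's bound on the total bandwidth \cite{Last94}, the dimension bounds of \cite{JK,BJK}, and the study of the diffusion exponent in \cite{Diff}. They use exact algebraic features of these models, such as the chiral gauge, which a general analytic potential does not have.

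We turn the theorem of Zhang and Zhao into an equivalence, in the same generality, and we determine how far below $1$ the exponent must then fall. Put
$$\beta_*(p):=\max\Big(\frac12,\ \frac p{p+1}\Big).$$
The terms ``critical'' and ``acceleration'' are recalled in Subsection \ref{ss:cocycle}.

\begin{thm}\label{main}
Let $\alpha\in\R\setminus\Q$ and $V\in C^\omega(\T,\R)$. There is a compact, at most countable set $\cE\subset\R$ such that the following hold for a.e.\ $\theta$.
\begin{itemize}
\item[1)] For every $p>0$, with closures taken in $\ell^2(\Z)$,
$$\cH_{\rm s}(\theta)=cl\{u\in\cW^\infty:\beta_u^-(p)<1\}=cl\{u\in\cW^\infty:\beta_u^-(p)\le\beta_*(p)\}.$$
\item[2)] If $u\in\cW^\infty\cap\cH_{\rm s}(\theta)$ and the support of the spectral measure of $u$ does not meet $\cE$, then $\beta_u^-(p)\le\beta_*(p)$ for every $p>0$.
\end{itemize}
The set $\cE$ consists of critical energies of acceleration at least $2$. It is empty if $V$ is a trigonometric polynomial of degree $d\ge1$ with $|\hat V(d)|\ge1$.

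In particular, for a.e.\ $\theta$ and any $p>0$, the operator $L_\theta$ is purely a.c.\ if and only if $\beta_u^-(p)=1$ for all $u\in\cW^\infty\setminus\{0\}$, and if and only if $\beta^-_u(p)>\beta_*(p)$ for all such $u$.
\end{thm}

For $p\ge1$ the constant in 2) cannot be lowered.

\begin{thm}\label{sharp}
Let $V(\theta)=2\cos2\pi\theta$ and let $u=e_0$ be the unit vector at the origin. There is a dense set of irrational $\alpha$ for which, for a.e.\ $\theta$,
$$\beta_u^-(p)=\frac p{p+1}\quad\text{for all }p\ge1 .$$
\end{thm}

\begin{rema}
When $\cE$ is empty, Theorem \ref{main} and \cite{CL} give a dichotomy for every $u\in\cW^\infty$: either $u$ has an a.c.\ component and $\beta^-_u(p)=1$, or $\beta_u^-(p)\le\beta_*(p)$. By Theorem \ref{sharp}, a singular state can be superdiffusive at all large times, with $\beta^-_u(2)=\frac23$, and can have $\beta_u^-(p)\to1$ as $p\to\infty$. So neither a diffusive bound on the second moment nor a light cone $|n|\le t^{1-c}$ holds for all frequencies, even along a sequence of times.
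\end{rema}

\begin{rema}
Three points are not settled here. We do not know whether $\cE$ can always be dropped from 2), whether a gap persists at every phase, or what the best constant is for $p<1$.
\end{rema}

\noindent{\bf Idea of Proof.}
Let $q$ be a denominator of $\alpha$. Only energies with Lyapunov exponent at most about $1/q$ can carry the wave packet beyond distance $2q$. The main step, Proposition \ref{prop:measure}, shows that near a critical energy these energies have measure at most about $1/q$. This replaces Last's bandwidth bound. A trace estimate then bounds the $p$-th moment by $q^p+t^p/q$ for $p\geq1$, and the choice $t=q^{1+1/p}$ gives the exponent.

To prove the measure estimate we complexify the phase, as Herman \cite{Her} and Avila \cite{A1} do. There the cocycle is uniformly hyperbolic, and after a gauge transformation the Green's function is nearly constant above the diagonal. It therefore has large matrix elements between flat vectors. Convexity carries this to real phases, where a weak $L^1$ bound limits the set of energies at which it can happen. There are two obstacles.
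\begin{itemize}
\item The gauge depends on the energy, so the transformed resolvent need not be a Herglotz function. We restore this property using the fact that no current flows at a critical energy.
\item For Liouville $\alpha$ the gauge cannot be found by solving a cohomological equation. We control the remaining Birkhoff sums only at close returns of the rotation, and we support the flat vectors on such returns.
\end{itemize}

\section{Preliminaries and notations}

\subsection{Schr\"odinger operator and Schr\"odinger cocycle}\label{ss:cocycle}

Let $\Sigma$ be the spectrum of $L_\theta$. Fix $y_V>0$ such that $V$ is holomorphic near $\{|\Im\theta|\le y_V\}$. The equation $L_\theta\psi=z\psi$ is described by the cocycle
$$A_z(\theta)=\begin{pmatrix}V(\theta)-z&-1\\1&0\end{pmatrix},\qquad A_z^{(n)}(\theta)=A_z(\theta+(n-1)\alpha)\cdots A_z(\theta).$$

\subsubsection{Lyapunov exponent and acceleration}
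Let $\gamma(z,y)$ be the Lyapunov exponent of $(\alpha,A_z(\cdot+\ii y))$ and let $\gamma(z)=\gamma(z,0)$. The function $\gamma$ is continuous on $\R$ \cite{BJ}. By the Thouless formula, $\gamma(E+\ii s)$ is even in $s$ and increasing in $|s|$.

We use the following facts from \cite{A1}. The function $y\mapsto\gamma(z,y)$ is convex and piecewise affine, with slopes in $2\pi\Z$. If it is positive and affine near $y$, then $(\alpha,A_z(\cdot+\ii y))$ is uniformly hyperbolic. Uniform hyperbolicity is an open condition, and the invariant directions are holomorphic in $(\theta,z)$. For real $E$, the {\bf acceleration} $\omega(E)$ is the right slope at $y=0$ divided by $2\pi$. It is upper semicontinuous.

An energy $E\in\Sigma$ is {\bf subcritical} if $\gamma(E)=\omega(E)=0$, {\bf critical} if $\gamma(E)=0<\omega(E)$, and {\bf supercritical} if $\gamma(E)>0$. In the last case $\omega(E)>0$ as well. So the non-subcritical spectrum
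$$\Sn:=\{E\in\Sigma:\omega(E)\ge1\}$$
is compact.

\subsubsection{Absolutely continuous spectrum}
Two known theorems are needed, and only in Subsection \ref{ss:proof}.

\begin{thm}[Avila \cite{A2,A3}]\label{avila}
For every irrational $\alpha$, every $V\in C^\omega(\T,\R)$ and a.e.\ $\theta$, the operator $L_\theta$ is purely a.c.\ on $\Sigma\setminus\Sn$.
\end{thm}

This is the standard spectral consequence of the almost reducibility of subcritical cocycles. Such cocycles are conjugate to rotations for a full measure set of rotation numbers; see \cite[Section 1.1]{AFK} and the survey \cite{MJ}.

\begin{thm}[{Chen--Li \cite[Theorem 1]{CL}}]\label{chenli}
For any $\theta$ and $p>0$, if $\lan u\ran_p<\infty$ and $u\notin\cH_{\rm s}(\theta)$, then $\lan u(t)\ran_p^2\asymp t^p$ as $t\to\infty$.
\end{thm}

\subsubsection{Green's functions}
For an interval $\Lambda\subset\Z$, let $L_\Lambda$ be the restriction of $L_\theta$ to $\ell^2(\Lambda)$. Put $G_\Lambda=(L_\Lambda-z)^{-1}$ and $G=G_\Z$. Cramer's rule and the resolvent identity give
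\begin{equation}\label{res}
\begin{aligned}
G_{[a,\infty)}(a,n)&=G_{[a,\infty)}(b+1,n)/\det(L_{[a,b]}-z),&& a\le b<n,\\
G_\Lambda(n',n)&=G_\Lambda(n',a-1)\,G_{[a,\infty)}(a,n),&& n'<a\le n,\ \ \Lambda\supset[n',\infty).
\end{aligned}
\end{equation}
Up to sign, the entries of $A_z^{(n)}(\theta)$ are the determinants $\det(L_{[a,b]}-z)$ with $a\in\{0,1\}$ and $b\in\{n-2,n-1\}$.

Let $0<\Im z\le1$ and $m(\theta)=G_{[0,\infty)}(0,0)$. For $|\Im\theta|\le c\Im z$ the function $m$ is holomorphic, $\Im m>0$, and $\gamma(z,y)=-\int_\T\log|m(x+\ii y)|dx$. As $\log m$ is single valued, $\gamma(z,\cdot)$ is constant near $0$. Convexity and the Combes--Thomas estimate now give
\begin{equation}\label{CT}
\gamma(z,y)\ge\gamma(z)\ge c\,|\Im z|,\qquad |y|\le y_V .
\end{equation}
By complex conjugation this also holds for $-1\le\Im z<0$.

\begin{lemma}\label{lem:mean}
Let $z=E+\ii\varepsilon$ lie in a fixed bounded set, with $0<\varepsilon\le\frac12$. For all $n\geq 1$,
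$$\int_\T\log\|A_E^{(n)}\|_{\rm HS}\,d\theta\le\int_\T\log\|A_z^{(n)}\|_{\rm HS}\,d\theta\le n\gamma(z)+C\log\frac1\varepsilon .$$
\end{lemma}

\begin{proof}
The entries are polynomials in $z$ with real zeros, which gives the first inequality. By \eqref{res}, $G_{[0,\infty)}(0,n)=\prod_{j=0}^nm(\theta+j\alpha)$, and hence
$$|\det(L_{[0,n-1]}-z)|\le\varepsilon^{-1}\prod_{j=0}^n|m(\theta+j\alpha)|^{-1}.$$
Since $|m|\le1/\varepsilon$, the other entries obey this bound with $\varepsilon^{-3}$ in place of $\varepsilon^{-1}$. Take logarithms and integrate.
\end{proof}

\subsubsection{Smooth functions of the operator}
Let $0<\varepsilon\le1$, and let $f$ be supported in a fixed bounded set, with $|f^{(j)}|\le C_j\varepsilon^{-j}$ for all $j$. For any $\nu\geq1$, the Helffer--Sj\"ostrand formula \cite[Chapter 2]{Dav} provides $\tilde f$, supported in $\supp f+\ii[-\varepsilon,\varepsilon]$, such that
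\begin{equation}\label{HS}
f(L_\theta)=\frac1\pi\int\bar\partial\tilde f(z)\,(L_\theta-z)^{-1}dxdy,\qquad|\bar\partial\tilde f(x+\ii y)|\le C_\nu\,\varepsilon^{-1}(|y|/\varepsilon)^\nu .
\end{equation}
Let $(Xu)_n=nu_n$. The $j$-fold commutator of $X$ with the resolvent has norm at most $C_j|y|^{-j-1}$. This gives the first bound below, for every $j$. The second follows by conjugating with $e^{\pm X}$.
\begin{equation}\label{kernel}
|f(L_\theta)(n,n')|\le\frac{C_j\,\varepsilon^{-j-1}}{(1+|n-n'|)^{j}},\qquad|e^{-\ii tL_\theta}(n,n')|\le e^{C|t|-|n-n'|}.
\end{equation}
Both hold for rational $\alpha$ too.

\subsection{Denominators of the continued fraction expansion}

Let $b_j/q_j$ be the convergents of $\alpha$. We call the $q_j$ the denominators. Since $|\alpha-b_j/q_j|\le1/(q_jq_{j+1})$, any $q_j$ consecutive points of an orbit meet every arc of length $3/q_j$. The next lemma is an argument of \cite{JL,DT}, with the dependence on $\gamma(z)$ made explicit.

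\begin{lemma}\label{lem:barrier}
For every large denominator $q$, every $\theta\in\T$ and every non-real $z$ in a fixed bounded set,
$$|G(0,n)|\le C|\Im z|^{-2}e^{-cq\gamma(z)},\qquad|n|>2q .$$
\end{lemma}

\begin{proof}
Let $l=\lfloor c_1q\rfloor$ with $c_1$ small, and let $M(y)=\max_x\|A_z^{(l)}(x+\ii y)\|$. Then $\log M$ is convex, $M(0)\ge e^{l\gamma(z)}\ge1$, and $M(\pm y_V)\le e^{Cl}$. So $M(y)\le M(0)e^{Cl|y|}$, and Cauchy's estimate gives $\|\partial_\theta A_z^{(l)}\|\le ClM(0)$ on $\T$. If $c_1$ is small enough, it follows that $\|A_z^{(l)}\|\ge\frac12e^{l\gamma(z)}$ on an arc of length $3/q$. Hence some interval $[a,b]\subset[1,2q]$ has $|\det(L_{[a,b]}-z)|\ge\frac14e^{l\gamma(z)}$. Now \eqref{res} gives the claim for $n>2q$. The case $n<-2q$ is symmetric.
\end{proof}

\subsection{Notations}
1) We write $\|x\|=\dist(x,\Z)$ for $x\in\R$, and $|S|$ for the Lebesgue measure of $S\subset\R$.

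\noindent 2) The vectors $e_n$ form the standard basis of $\ell^2(\Z)$. Inner products are linear in the second variable. The {\bf mass} of $u$ on a set of sites is the sum of $|u_n|^2$ over that set.

\noindent 3) For a function $\phi$ of $\theta$, $\hat\phi_l$ is its $l$-th Fourier coefficient and $\phi^{[n]}(\theta)=\sum_{j=0}^{n-1}\phi(\theta+j\alpha)$.

\noindent 4) The constants $c,C>0$, and those implied by $\lesssim$, $\asymp$ and $O(\cdot)$, may change from line to line. In Sections 2 to 4 they do not depend on the phase, on the variable energy, or on the scales $\delta$, $q$, $t$.

\section{Small Lyapunov exponents near a critical energy}

\subsection{Hyperbolicity at complex phases}

Fix a critical energy $E_0$ and let $k=\omega(E_0)\ge1$. For small $y>0$ we have $\gamma(E_0,y)=2\pi ky$, so the cocycle is uniformly hyperbolic at these heights. Neither invariant direction is identically a coordinate axis, because $A_z$ preserves neither axis. We can therefore choose a strip
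$$W=\{y_1\le\Im\theta\le y_2\},\qquad0<y_1<y_2,$$
and a closed disc $D$ centered at $E_0$, such that near $W\times D$ the cocycle is uniformly hyperbolic and both directions avoid both axes.

Write the unstable and stable directions at $\theta+\alpha$ as $(\lambda_+(\theta,z),1)$ and $(\lambda_-(\theta,z),1)$. The functions $\lambda_\pm$ and $g:=(\lambda_+-\lambda_-)^{-1}$ are holomorphic and have no zeros near $W\times D$. The recursions $\psi^\pm_{n+1}=\lambda_\pm(\theta+n\alpha,z)\psi_n^\pm$ define solutions of $L_\theta\psi=z\psi$. As $n$ increases, $\psi^+$ grows and $\psi^-$ decays, at a uniform exponential rate.

We have $\gamma(z,y)=\int_\T\log|\lambda_+(x+\ii y,z)|dx$. So $\lambda_+$ has winding number $-k$, and $\lambda_+=e^{-2\pi\ii k\theta+\varphi}$ with $\varphi$ holomorphic and $1$-periodic in $\theta$. Put $\ell(z):=\Re\hat\varphi_0(z)$. This function is harmonic and $\ell(E_0)=0$. By convexity,
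\begin{equation}\label{ell}
\gamma(z,y)\ge2\pi ky+\ell(z)\quad\text{for }0\le y\le y_2,\qquad\text{with equality on }[y_1,y_2].
\end{equation}

\begin{prop}\label{prop:measure}
There is an open interval $J\subset D$ centered at $E_0$ with the following property. For every $C_0>0$ there is $C>0$ such that, for all small $\delta>0$,
$$\big|\{E\in J:\ \ell(E)\ge-C_0\delta,\ \ \gamma(E+\ii\delta^3)\le\delta\}\big|\le C\delta\log^2\frac1\delta .$$
\end{prop}

Until the end of Subsection \ref{ss:det}, $S$ denotes the set in the proposition.

We first split $\varphi$. The function $\varphi_-=\frac12\hat\varphi_0+\sum_{l<0}\hat\varphi_le^{2\pi\ii l\theta}$ is holomorphic near $\{\Im\theta\le y_2\}\times D$. Define
$$a(\theta,z):=-\ii\Big(\varphi_-(\theta,z)-\overline{\varphi_-(\bar\theta,\bar z)}\Big),\qquad\rho:=\varphi-\ii a .$$
Then $a$ is holomorphic near $\{|\Im\theta|\le y_2\}\times D$, and it is real when $\theta$ and $z$ are real. The function $\rho$ has no negative Fourier modes, so it is bounded and holomorphic for $\Im\theta\ge y_1$. For real $E$ we have $\hat\rho_0(E)=\ell(E)$. The gauge is
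$$\sigma_n(\theta,z):=\sum_{j=0}^{n-1}\big(a(\theta+j\alpha,z)-2\pi k(\theta+j\alpha)\big).$$
The function $e^{\ii\sigma_n}$ is $1$-periodic in $\theta$. For $\theta\in W$ and $0\le n\le n'$,
\begin{equation}\label{prod}
\psi^+_{n'}/\psi^+_n=e^{\ii(\sigma_{n'}-\sigma_n)}\exp\rho^{[n'-n]}(\theta+n\alpha,z).
\end{equation}
At $z=E_0$, both $\Re\rho$ and $\Im a$ have zero mean on each horizontal circle of $W$. By unique ergodicity and continuity, we may shrink $D$ so that
\begin{equation}\label{crude}
|\Re\rho^{[n]}|+|\Im a^{[n]}|\le y_1n+C\quad\text{on }W\times D,\quad n\ge0 .
\end{equation}

The following lemma says that no current flows at $E_0$. It is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:current}
For every $\kappa>0$ there are $R,K>0$ such that, for all $\theta\in\T$, all finite intervals $\Lambda$ with at least $R$ sites, and all $v\in\ell^2(\Lambda)$,
$$\sum_{n,n+1\in\Lambda}|\Im(\bar v_nv_{n+1})|\le\kappa\|v\|^2+K\|(L_\Lambda-E_0)v\|^2 .$$
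\end{lemma}

\subsection{Birkhoff sums at close returns}

Let $y_*=\frac12(y_1+y_2)$ and $W'=\{y_*\le\Im\theta\le y_2\}$.

\begin{lemma}\label{lem:birk}
Let $E\in S$, $z=E+\ii\delta^3$ and $M\ge1$. If $0\le n\le1/(M\delta)$ and $\|n\alpha\|\le1/M$, then
$$|\rho^{[n]}(\theta,z)|\le\frac CM\log\frac1\delta,\qquad\theta\in W',$$
with $C$ independent of $M$.
\end{lemma}

\begin{proof}
First take any $1\le n\le1/\delta$, and work at the real energy $E$. The function
$$v(\theta)=\log\|A_E^{(n)}(\theta)\|_{\rm HS}-\log|e^{\ii\sigma_n(\theta,E)}|$$
is subharmonic for $0\le\Im\theta\le y_2$. On $\T$ it is nonnegative, and $\int_\T v\lesssim\log\frac1\delta$ by Lemma \ref{lem:mean}. On $W$, hyperbolicity and \eqref{prod} give $|v-\Re\rho^{[n]}|\le C_1$.

Let $b=4C_1/(y_2-y_1)$ and $v_1=\Re\rho^{[n]}+b(\Im\theta-y_*)$. Then $v_1<v$ near the lower edge of $W$, and $v_1>v$ near the upper edge. Define $\tilde v$ to be $v$ below $W$, $\max(v,v_1)$ on $W$, and $v_1$ above $W$. The function $\tilde v-b\Im\theta$ is subharmonic and bounded above on the upper half-cylinder. So it is at most the Poisson integral of $v|_\T$. Consequently $\Re\rho^{[n]}\le C\log\frac1\delta$ on the circle $\Im\theta=y_1$.

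The mean of $\Re\rho^{[n]}$ on this circle is $n\ell(E)\ge-C_0$, so its $L^1$ norm there is $O(\log\frac1\delta)$. As $\rho$ has no negative modes,
$$|\hat\rho_l(E)|\,e^{-2\pi ly_1}\Big|\frac{\sin\pi nl\alpha}{\sin\pi l\alpha}\Big|\lesssim\log\frac1\delta,\qquad l\ge1,\quad1\le n\le1/\delta .$$
Let $d_l=\min(1/\delta,1/\|l\alpha\|)$. For $n=\lfloor d_l/2\rfloor$ the quotient of sines is $\gtrsim d_l$. Hence
\begin{equation}\label{coef}
|\hat\rho_l(E)|\,e^{-2\pi ly_1}d_l\lesssim\log\frac1\delta .
\end{equation}

Now let $n$ be as in the statement. The quotient of sines is at most
$$\min\Big(n,\frac{2l\|n\alpha\|}{\|l\alpha\|}\Big)\le\frac{2ld_l}M .$$
By \eqref{coef}, the modes $l\ge1$ of $\rho^{[n]}(\cdot,E)$ contribute at most $\frac CM\log\frac1\delta\sum_lle^{-2\pi l(y_*-y_1)}$ on $W'$. The zero mode contributes $n|\ell(E)|\le C/M$, since $-C_0\delta\le\ell(E)\le\gamma(E)\le\delta$. Replacing $E$ by $z$ changes $\rho^{[n]}$ by $O(n\delta^3)$.
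\end{proof}

\subsection{Proof of Proposition \ref{prop:measure}}\label{ss:det}

Let $M=\lceil C_2\log\frac1\delta\rceil$, with $C_2\geq 1$ so large that the bound in Lemma \ref{lem:birk} is at most $\frac1{10}$. Let $N=\lfloor1/(M\delta)\rfloor$. By the pigeonhole principle there is $\cN\subset\{0,\dots,N-1\}$ such that $\|(n-n')\alpha\|\le1/M$ for all $n,n'\in\cN$, and
\begin{equation}\label{card}
N_0:=\#\cN\ge N/M\gtrsim\big(\delta\log^2\tfrac1\delta\big)^{-1}.
\end{equation}
Let $\Lambda=[0,(2M+2)N]$ and $\cN_i=2iN+\cN$ for $1\le i\le M$. Let $F:\C^M\to\ell^2(\Lambda)$ be the isometry with columns $N_0^{-1/2}{\bf 1}_{\cN_i}$. With $\sigma={\rm diag}(\sigma_n)$, define
$$\tilde L(\theta,z):=e^{-\ii\sigma}L_\Lambda e^{\ii\sigma},\qquad\Gamma(\theta,z):=F^*(\tilde L-z)^{-1}F .$$
Note that $F$ does not depend on $\theta$ or $z$.

\smallskip
\noindent{\it Step 1: the determinant at complex phases.} Let $E\in S$, $z=E+\ii\delta^3$ and $\theta\in W'$. The solution vanishing at the site $-1$ is $\psi^+_n/\psi^+_{-1}-\psi^-_n/\psi^-_{-1}$. At distance at least $N$ from the left end of $\Lambda$, it is a multiple of $\psi^+$ up to a relative error $O(e^{-cN})$. The same is true at the right end, with $\psi^-$. It follows that
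\begin{equation}\label{detL}
\log|\det(L_\Lambda-z)|=\sum_{n\in\Lambda}\log|\lambda_+(\theta+n\alpha,z)|+O(1).
\end{equation}
It also follows that, for $n\le n'$ in $\bigcup_i\cN_i$,
$$G_\Lambda(n,n')=G_\Lambda(n',n)=g(\theta+n'\alpha)\,\frac{\psi_n^+}{\psi_{n'}^+}\,\big(1+O(e^{-cN})\big).$$
Let $\tilde G=(\tilde L-z)^{-1}$. By \eqref{prod}, for the same $n\le n'$,
\begin{align*}
\tilde G(n,n')&=g(\theta+n'\alpha)\exp\big(-\rho^{[n'-n]}(\theta+n\alpha,z)\big)\big(1+O(e^{-cN})\big),\\
\tilde G(n',n)&=e^{-2\ii(\sigma_{n'}-\sigma_n)}\tilde G(n,n').
\end{align*}
Since $4\pi k-2>9$, \eqref{crude} gives
\begin{equation}\label{tri}
|\tilde G(n,n')|\lesssim e^{y_1(n'-n)},\qquad|\tilde G(n',n)|\lesssim e^{-9y_1(n'-n)}.
\end{equation}

Fix a site $n_i\in\cN_i$. By Lemma \ref{lem:birk} and the continuity of $g$, the ratio $\tilde G(n,n')/g(\theta+n_i\alpha)$ is within $\frac12$ of $1$ for all $n\le n'$ in $\cN_i$. The pairs in the opposite order contribute $O(1)$ to $\Gamma_{ii}$, by \eqref{tri}. Hence $|\Gamma_{ii}|\asymp N_0$. For $i<j$, \eqref{tri} gives
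$$|\Gamma_{ij}|\lesssim N_0e^{3y_1N(j-i)},\qquad|\Gamma_{ji}|\lesssim N_0e^{-9y_1N(j-i)}.$$
After conjugation by ${\rm diag}(e^{6y_1Ni})$, all off-diagonal entries are $O(N_0e^{-3y_1N|i-j|})$. Therefore
\begin{equation}\label{detG}
\log|\det\Gamma(\theta,z)|=M\log N_0+O(M),\qquad\theta\in W'.
\end{equation}

\smallskip
\noindent{\it Step 2: return to real phases.} The function
$$\Psi(\theta):=\det(L_\Lambda-z)\det\Gamma=(-1)^M\det\begin{pmatrix}\tilde L-z&F\\F^*&0\end{pmatrix}$$
is holomorphic and $1$-periodic for $|\Im\theta|\le y_2$. So $I(y)=\int_\T\log|\Psi(x+\ii y)|dx$ is convex. By \eqref{ell}, \eqref{detL} and \eqref{detG},
$$I(y)=\#\Lambda\cdot(2\pi ky+\ell(z))+M\log N_0+O(M),\qquad y_*\le y\le y_2 .$$
At $y=0$ the graph of $I$ lies above the line through its points over $y_*$ and $y_2$. Since $\#\Lambda\lesssim1/\delta$ and $\ell(z)\ge-C\delta$, this gives $I(0)\ge M\log N_0-CM$. By Lemma \ref{lem:mean}, $\int_\T\log|\det(L_\Lambda-z)|d\theta\le CM$. Subtracting, we obtain
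\begin{equation}\label{lower}
\int_\T\frac1M\log|\det\Gamma(\theta,E+\ii\delta^3)|\,d\theta\ge\log N_0-C,\qquad E\in S .
\end{equation}

\smallskip
\noindent{\it Step 3: a Herglotz function.} Now let $\theta$ be real and let $z\in D$ be any point with $s=\Im z>0$. The numbers $\tau_n=\Im(\sigma_{n+1}-\sigma_n)=\Im a(\theta+n\alpha,z)$ are $O(s)$. Given $w\in\ell^2(\Lambda)$, put $f=(\tilde L-z)w$ and $v=e^{\ii\Re\sigma}w$. A direct computation gives
$$\Im\lan w,\tilde Lw\ran=2\sum_n\sinh\tau_n\,\Im(\bar v_nv_{n+1}),\qquad\|(L_\Lambda-E_0)v\|\le\|f\|+C|z-E_0|\,\|w\| .$$
By Lemma \ref{lem:current},
$$\Im\lan f,w\ran=s\|w\|^2-\Im\lan w,\tilde Lw\ran\ge s\big(1-C\kappa-CK|z-E_0|^2\big)\|w\|^2-CKs\|f\|^2 .$$
Fix $\kappa$ small, and then shrink $D$. These choices do not depend on $\delta$ or $C_0$. We get
$$\Im\lan f,w\ran\ge\frac s2\|w\|^2-\frac12\|f\|^2 .$$
Thus $\|\tilde G\|\le C/s$ and $\Im\Gamma\ge-\frac12$. The spectrum of $\Gamma+\ii$ lies in the upper half-plane, so
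$$\Phi(z):=\exp\Big(\frac1M\tr\log(\Gamma(\theta,z)+\ii)\Big)$$
is holomorphic in the upper half of $D$, with $\Im\Phi>0$ and $|\Phi|\le C/s$. Also $(\Gamma+\ii)^*(\Gamma+\ii)=\Gamma^*\Gamma+2\Im\Gamma+1\ge\Gamma^*\Gamma$. Hence $|\det\Gamma|\le|\Phi|^M$.

\smallskip
\noindent{\it Step 4: the weak $L^1$ bound.} This is the classical argument for Kolmogorov's inequality. Let $4r$ be the radius of $D$ and let $J=(E_0-r,E_0+r)$. For $\lambda>0$, the harmonic function $\Re\frac{\Phi}{\Phi+\ii\lambda}$ lies between $0$ and $|\Phi|/\lambda$, and it is at least $\frac14$ where $|\Phi|\ge\lambda$. Represent its value at $E_0+\ii(\delta^3+r)$ by harmonic measure on the upper half-disc of radius $3r$ centered at $E_0+\ii\delta^3$. This gives
$$|\{E\in J:|\Phi(E+\ii\delta^3)|\ge\lambda\}|\le C/\lambda .$$
So $\int_S|\Phi(E+\ii\delta^3)|^{1/2}dE\le C|S|^{1/2}$. If $|S|>0$, Jensen's inequality yields
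$$\frac1{|S|}\int_S\frac1M\log|\det\Gamma(\theta,E+\ii\delta^3)|\,dE\le\log\frac C{|S|},\qquad\theta\in\T .$$
Integrate in $\theta$ and compare with \eqref{lower}. We find $|S|\le C/N_0$, and \eqref{card} finishes the proof.\qed

\subsection{The exceptional set}

Define
$$S_\delta:=\{E\in\R:\ \dist(E,\Sn)\le\delta,\ \ \gamma(E+\ii\delta^3)\le\delta\}.$$
Let $\cU$ be the union of all open intervals $I$ for which $|S_\delta\cap I|=O(\delta\log^2\frac1\delta)$ as $\delta\to0$. The set in Theorem \ref{main} is the compact set $\cE:=\Sn\setminus\cU$.

\begin{cor}\label{cor:E}
{\rm(1)} There is an open set $\cU_0\subset\cU$ such that $\cU_0\cap\Sigma\subset\Sn$ and $\Sn\setminus\cU_0$ is at most countable. In particular $\cE$ is at most countable.

{\rm(2)} Every point of $\cE$ is critical, with acceleration at least $2$.

{\rm(3)} If $V$ is a trigonometric polynomial of degree $d\ge1$ with $|\hat V(d)|\ge1$, then $\Sn=\Sigma$ and $\cE=\emptyset$.
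\end{cor}

\begin{proof}
By continuity, $\{E\in\R:\gamma(E)>0\}\subset\cU$. Let $E_0$ be critical, with $k$, $\ell$ and $J$ as above.

(1) If $E\in J$ is critical with acceleration $k$, then $\gamma(E,\cdot)$ is affine on $[0,y_2]$, so $\ell(E)=0$. Since $\ell$ is real analytic, either $E_0$ is isolated among the critical energies of acceleration $k$, or $\ell\equiv0$ on $J$. The first case occurs for at most countably many $E_0$. In the second case $J\subset\cU$ by Proposition \ref{prop:measure}, and $J$ contains no subcritical energy by \eqref{ell}. Let $\cU_0$ be the union of these intervals and of $\{\gamma>0\}$.

(2) If $\ell\ge0$ on $\Sn\cap J$, then $\ell\ge-C_0\delta$ on $S_\delta$ near $E_0$, so $E_0\in\cU$. This is the case when $k=1$, because $\gamma(E,y)\ge2\pi y$ for $E\in\Sn$ and $y\geq0$.

(3) Herman's bound \cite{Her} gives $\gamma(E,y)\ge2\pi dy$ for all real $E$ and $y\geq 0$. So no energy is subcritical. All slopes are at most $2\pi d$, so a critical energy has $k=d$ and $\ell\ge0$ on $J$.
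\end{proof}

\section{Growth of the diffusion norm}

\subsection{An upper bound averaged over the phase}

\begin{prop}\label{prop:dyn}
Let $\mathcal K\subset\Sn\setminus\cE$ be compact, and let $p,\eta>0$. For a denominator $q$, put $T=q^{1/\beta_*(p)}$. For all large $q$ there is a smooth function $f$, equal to $e^{-\ii TE}$ on $\mathcal K$, such that
$$\int_\T\lan f(L_\theta)e_0\ran_p^2\,d\theta\lesssim q^{p+\eta}.$$
\end{prop}

\begin{proof}
Put $\varepsilon=1/T\in[q^{-2},q^{-1}]$ and $\delta=q^{-1}\log^2q$. Choose $0\le\chi\le1$, equal to $1$ on $\mathcal K$ and supported within distance $\varepsilon$ of $\mathcal K$, with $|\chi^{(j)}|\le C_j\varepsilon^{-j}$. Let $f(E)=e^{-\ii TE}\chi(E)$. Then \eqref{HS} and \eqref{kernel} apply, and $|f|\le1$. By H\"older's inequality the case $p<1$ follows from the case $p=1$. So we assume $p\ge1$, which means $T=q^{1+1/p}$.

Let $S=S_\delta\cap\supp\chi$. Since $\mathcal K$ is a compact subset of $\cU$, we have $|S|\lesssim q^{-1}\log^4q$. Split the integral in \eqref{HS} as $f(L_\theta)=f_1(L_\theta)+f_2(L_\theta)$, according to whether $x\in S$ or $x\notin S$.

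\smallskip
\noindent{\it The slow part.} If $x\in\supp\chi\setminus S$ and $|y|\ge\delta^3$, then $\gamma(x+\ii y)>\delta$. Lemma \ref{lem:barrier} then gives $|G(n,0)|\lesssim\delta^{-6}e^{-c\log^2q}$ for $|n|>2q$. The region $|y|<\delta^3$ contributes $O(\varepsilon^{-1}(\delta^3/\varepsilon)^\nu)$ in norm, and $\delta^3/\varepsilon\le q^{-1/2}$. With $\nu=24$ we obtain
\begin{equation}\label{slow}
|f_2(L_\theta)(n,0)|\lesssim q^{-10},\qquad|n|>2q .
\end{equation}

\noindent{\it The fast part.} Let $\Pi$ be the projection onto the sites $n>0$. The commutator $[\Pi,G]=-G[\Pi,L_\theta]G$ has rank at most $2$ and norm at most $2/|y|$. By \eqref{HS}, the trace norm of $[\Pi,f_1(L_\theta)]$ is $O(|S|/\varepsilon)$. Its operator norm is at most
$$2\sup_{E\in\R}|f_1(E)|\lesssim\sup_{E\in\R}\ \varepsilon^{-1}\int_S\int_{-\varepsilon}^\varepsilon\frac{dy\,dx}{|E-x-\ii y|}\lesssim\log q .$$
The square of the Hilbert--Schmidt norm is at most the product of these two norms. Exactly $|n|$ ordered pairs of sites with difference $n$ are separated by $\Pi$. So, by covariance,
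\begin{equation}\label{fast}
\int_\T\sum_n|n|\,|f_1(L_\theta)(n,0)|^2d\theta=\int_\T\|[\Pi,f_1(L_\theta)]\|_{\rm HS}^2\,d\theta\lesssim\frac Tq\log^5q .
\end{equation}

Let $0<\eta'<1$. The sites $|n|\le2q$ contribute $O(q^p)$ to the moment. The sites $|n|>T^{1+\eta'}$ contribute $O(1)$, by \eqref{kernel} with $j$ large. By \eqref{slow} and \eqref{fast}, the average contribution of the remaining sites is
$$\lesssim T^{(1+\eta')(p-1)}\,\frac Tq\log^5q .$$
Since $T^p/q=q^p$, the result follows for $\eta'$ small.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{ss:proof}

The assertions about $\cE$ are in Corollary \ref{cor:E}. Let $\cH_{\rm ns}(\theta)$ be the range of the spectral projection of $L_\theta$ on $\Sn$. By Theorem \ref{avila}, $\cH_{\rm s}(\theta)\subset\cH_{\rm ns}(\theta)$ for a.e.\ $\theta$. We prove 2) for the larger space $\cH_{\rm ns}(\theta)$.

Fix rational numbers $p,\eta>0$ and let $\mathcal K=\{E\in\Sn:\dist(E,\cE)\ge\eta\}$. With $f$ and $T$ as in Proposition \ref{prop:dyn}, put
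$$Z_q(\theta)=\sum_{n\in\Z}(1+n^2)^{-1}\lan f(L_{\theta+n\alpha})e_0\ran_p^2 .$$
Then $\int_\T Z_q\lesssim q^{p+\eta}$. Denominators grow at least geometrically. By the Borel--Cantelli lemma, for a.e.\ $\theta$ we have $Z_q(\theta)\le q^{p+2\eta}$ for all large denominators $q$.

Suppose that $u\in\cW^\infty$ has spectral measure supported in $\mathcal K$. Then $u(T)=f(L_\theta)u$. By covariance and the Cauchy--Schwarz inequality,
$$\lan u(T)\ran_p\lesssim\sum_n|u_n|(1+|n|)^{p/2}\lan f(L_{\theta+n\alpha})e_0\ran_p\le C_u\,Z_q(\theta)^{1/2}.$$
As $q=T^{\beta_*(p)}$, this gives $\beta_u^-(p)\le(1+2\eta/p)\beta_*(p)$. Any $u$ as in 2) qualifies for all small $\eta$, and only countably many null sets have been discarded. So $\beta_u^-(p)\le\beta_*(p)$ for rational $p$. The bound extends to all $p$, because $\beta_u^-$ is nondecreasing by H\"older's inequality and $\beta_*$ is continuous. This proves 2).

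For 1), consider finite linear combinations of the vectors $\chi(L_\theta)e_n$ with $\chi\in C_c^\infty(\cU_0)$. They lie in $\cW^\infty$ by \eqref{kernel}, and their spectral measures have compact support in $\Sn\setminus\cE$. For a.e.\ $\theta$ the countable set $\Sn\setminus\cU_0$ contains no eigenvalue, because the density of states has no atoms. For such $\theta$ these combinations are dense in $\cH_{\rm ns}(\theta)$. Hence
$$\cH_{\rm s}(\theta)\subset\cH_{\rm ns}(\theta)\subset cl\{u\in\cW^\infty:\beta_u^-(p)\le\beta_*(p)\}\subset cl\{u\in\cW^\infty:\beta_u^-(p)<1\}\subset\cH_{\rm s}(\theta),$$
where the last inclusion is Theorem \ref{chenli}. This proves 1). The final equivalence follows from 1) and Theorem \ref{chenli}.\qed

\section{Optimality of the exponent}

In this section $V(\theta)=2\cos2\pi\theta$ and $u(t)=e^{-\ii tL_\theta}e_0$. By Corollary \ref{cor:E}(3) and the proof just given, $\beta_u^-(p)\le p/(p+1)$ for $p\ge1$ and a.e.\ $\theta$. For very Liouville $\alpha$ we show that both terms of the bound $q^p+t^p/q$ really occur, without averaging in time.

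\subsection{The central band}

Let $b/q$ be a reduced fraction with $q\ge3$ odd, and let $H(x)$ be the $q$-periodic operator with frequency $b/q$ and phase $x$. By Chambers' formula its discriminant is $\Delta(E)+2\cos2\pi qx$. Here $\Delta$ is an odd polynomial with real simple zeros, whose critical values have modulus at least $4$. Moreover,
\begin{equation}\label{kras}
|\Delta'(0)|=q\sum_{l=0}^{(q-1)/2}P_l,\qquad P_l:=\prod_{j=1}^l\frac{\sin^2(\pi(2j-1)b/q)}{\sin^2(2\pi jb/q)} .
\end{equation}
These facts are in Krasovsky \cite[Sections 1 and 3]{Kra}.

Let $\pm E_1$ be the critical points of $\Delta$ closest to $0$. For each $x$, the interval $[-E_1,E_1]$ contains exactly one band of $H(x)$. On this interval $|\Delta'|\le|\Delta'(0)|$, since $\Delta'$ is even and has real zeros. Let $e^{\ii\xi}$ be the Floquet multiplier over one period. The band function $\mathsf E(x,\xi)$ is given by
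\begin{equation}\label{band}
\Delta(\mathsf E(x,\xi))=2\cos\xi-2\cos2\pi qx ,
\end{equation}
and the group velocity is $q\,\partial_\xi\mathsf E$.

\begin{lemma}\label{lem:sudler}
Suppose that the convergent $b'/q'$ preceding $b/q$ also has odd denominator. Then $|\Delta'(0)|\le C(q')\,q\log q$.
\end{lemma}

The proof is in Appendix \ref{app}. We next show that the central band carries mass about $1/q$ at a nearly constant speed.

\begin{lemma}\label{lem:I}
Let $0<\eta\le1$. Let $b/q$ be a convergent of $\alpha$, where $q$ is odd and large in terms of $\eta$, and suppose that $|\Delta'(0)|\le q\log^2q$. Let $Q$ be the next denominator. For $\theta$ outside a set of measure $\log^{-2}q$, which does not depend on $\eta$, and for $q^{1+\eta}\le t\le Q^{1/2}$, the mass of $u(t)$ on $\{|n|\ge t/(8\log^2q)\}$ is at least $cq^{-1}\log^{-10}q$. Here $c$ is an absolute constant.
\end{lemma}

\begin{proof}
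Write $H=H(\theta)$ and $\varepsilon=(q\log^2q)^{-1}$. The part of the central band where $|2\cos\xi|\le1$ is an interval of length at least $2\varepsilon$. By \eqref{band}, the group speed there is at least $\log^{-2}q$. Choose $0\le\chi\le1$ supported in this interval, equal to $1$ on an interval $I$ of length $\varepsilon$, with $|\chi^{(j)}|\le C_j\varepsilon^{-j}$. Let $v=\chi(H)e_0$.

The spectral measure $\mu_n$ of $e_n$ has density $|\psi_n|^2/2\pi$, where $\psi$ is the Bloch solution with $|\Im(\bar\psi_0\psi_1)|=1$. So $\mu_0(I)\mu_1(I)\ge(\varepsilon/2\pi)^2$. The $\theta$-average of $\mu_1([-E_1,E_1])$ is $1/q$. Outside a set of phases of measure $\log^{-2}q$ we therefore have $\mu_1(I)\le q^{-1}\log^2q$, and then
$$\|v\|^2\ge\mu_0(I)\gtrsim q^{-1}\log^{-6}q .$$

As in \cite{AsK}, the bounded operator $e^{\ii tH}Xe^{-\ii tH}-X$ is decomposable in the Floquet representation, and its compression to one band is $t$ times the group velocity. Hence
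$$\|(e^{\ii tH}Xe^{-\ii tH}-X)v\|\ge t\log^{-2}q\,\|v\| .$$
Call a quantity negligible if it is $O(t^{-j})$ for every $j$. Let $R=t^{1-\eta/4}$, so that $\varepsilon R\ge t^{\eta/8}$. By \eqref{kernel}, the part of the kernel of $\chi(H)$ with $|n-n'|>R$ is negligible, even with polynomial weights. In particular $\|Xv\|\le2R\|v\|$. So $w=e^{-\ii tH}v$ satisfies $\|Xw\|\ge\frac12t\log^{-2}q\,\|v\|$.

Again by \eqref{kernel}, the sites $|n|>Ct$ contribute a negligible amount to $\|Xw\|$. It follows that $w$ has mass $\gtrsim\log^{-4}q\,\|v\|^2$ on $\{|n|\ge t/(4\log^2q)\}$. Now $w=\chi(H)e^{-\ii tH}e_0$, and $\chi(H)$ is a contraction of range $R$ up to a negligible error. So $e^{-\ii tH}e_0$ has the mass claimed in the lemma. Finally, Duhamel's formula gives
$$\|u(t)-e^{-\ii tH}e_0\|\lesssim|\alpha-b/q|\int_0^t\|Xe^{-\ii sH}e_0\|\,ds\lesssim\frac{t^2}{qQ}\le\frac1q ,$$
which is much smaller than the square root of that mass.
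\end{proof}

\subsection{The wave packet does not refocus}

For $\alpha=b/q+h$ the dynamics is semiclassical, with classical Hamiltonian $\mathsf E$, as in Helffer--Sj\"ostrand \cite{HS}. The classical orbits are closed, but their periods differ. Only the first order of the symbolic calculus is needed to use this.

\begin{lemma}\label{lem:II}
Fix $b/q$ with $q\ge3$ odd, and $\kappa>0$. There are $c>0$ and a set of phases of measure at least $1-\kappa$ with the following property. Let $\theta$ be in this set, $\alpha=b/q+h$ with $0<|h|\le c$, and $1/c\le t\le ch^{-2}$. Then $u(t)$ has mass at least $c$ on $\{|n|\ge c\min(t,1/|h|)\}$.
\end{lemma}

\begin{proof}
By compactness it is enough to treat all $\theta$ near a fixed point with $\sin2\pi q\theta\ne0$. Constants may depend on this point and on $b/q$.

\smallskip
\noindent{\it Step 1: symbols.} A symbol is a family $a(x)$ of $q$-periodic operators, $(a(x)w)_n=\sum_ja_j(n,x)w_{n+j}$, with coefficients that are smooth in $x\in\T$ and rapidly decreasing in $j$ together with all their $x$-derivatives. Put
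$$(\Op(a)w)_n=\sum_ja_j(n,\theta+nh)w_{n+j}.$$
Then $L:=L_\theta=\Op(H)$. Taylor's formula gives, in operator norm,
\begin{equation}\label{calc}
\Op(a)\Op(a')=\Op(aa')+h\Op([a,X]\partial_xa')+O(h^2),\qquad\Op(a)^*=\Op(a^*)+O(h).
\end{equation}
By Duhamel's formula, $e^{\ii sL}=\Op(e^{\ii sH})+O(|h|(1+|s|)^C)$. Fourier inversion then gives $f(L)=\Op(f(H))+O(h)$ for smooth $f$.

A smooth function $a(x,\xi)$ defines a scalar symbol, with $e^{\ii\xi}$ standing for the shift by $q$ sites. It commutes with $H(x)$, and $[a,X]=-\ii q\partial_\xi a$. By first order perturbation theory, the compressions of $\partial_xH$ and $[H,X]$ to the central band are $\partial_x\mathsf E$ and $-\ii q\partial_\xi\mathsf E$.

\smallskip
\noindent{\it Step 2: an angle variable.} Let $Z=q(\partial_\xi\mathsf E\,\partial_x-\partial_x\mathsf E\,\partial_\xi)$. By \eqref{band}, for $0<|\Delta(E)|<4$ the level set $\mathsf E=E$ consists of $q$ congruent closed orbits of $Z$. They are symmetric under $\xi\mapsto-\xi$. Each is also symmetric about a vertical line on which $\sin2\pi qx=0$. Let $2\pi/\Omega(E)$ be their period. On each of the two energy ranges $\Omega$ is analytic, and it is not constant, since the period diverges as $E\to0$.

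Let $\vartheta$ be the angle variable defined by $Z\vartheta=\Omega$ and $\vartheta=0$ at the rightmost point of each orbit. It is odd in $\xi$. Moreover $\sin\vartheta$ vanishes only where $\sin\xi=0$, and $\cos\vartheta$ vanishes only on the vertical axis of symmetry. We can thus choose a compact interval $I\not\ni0$ in the interior of the central band of $H(\theta)$ such that $\Omega'\ne0$ on $I$, and $\sin\vartheta\cos\vartheta\ne0$ at the points $(\theta,\xi)$ with energy in $I$. Extend $\Omega$ smoothly from $I$ to $\R$.

Let $\chi\not\equiv0$ be smooth, real and supported in $I$. Let $a$ be $e^{\ii\vartheta}$ times a smooth real cutoff in $\mathsf E$ that equals $1$ on $I$ and vanishes away from $I$. Define
$$B=\chi(L)\Op(a)\chi(L)=Y+\ii Y',\qquad Y,\ Y'\ \text{self-adjoint}.$$
Since $a(x,-\xi)=\overline{a(x,\xi)}$, the matrix of $B$ is real. So $Y$ is real and $Y'$ is purely imaginary. By Step 1 and $Za=\ii\Omega a$,
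$$\ii[L,B]=h\Op\big(\chi(H)^2Za\big)+O(h^2)=\ii h\,\Omega(L)B+O(h^2).$$
The same holds for $B^*$ with $-\Omega$ in place of $\Omega$. Put $\tau=th$ and $Y(t)=e^{\ii tL}Ye^{-\ii tL}$. Integrating in time, we get
\begin{equation}\label{osc}
(Y(t)-Y)e_0=\big(\cos\tau\Omega(L)-1\big)Ye_0-\sin\tau\Omega(L)\,Y'e_0+O(th^2).
\end{equation}

\smallskip
\noindent{\it Step 3: comparison with the position.} Since $\cos\vartheta$ is even in $\xi$, there is a smooth function $f$ supported in $I$ with $f(\mathsf E)=\chi(\mathsf E)^2\cos\vartheta$ on the line $x=\theta$. Up to $O(h)$, the operator $Y-f(L)$ has a symbol that vanishes at $x=\theta$. So for every unit vector $w$,
$$\|(Y-f(L))w\|\lesssim\|\min(1,|hX|)w\|+|h| .$$
Taking $w=e_0$ and $w=u(t)$, we obtain $Ye_0=f(L)e_0+O(h)$ and
\begin{equation}\label{pos}
\|(Y(t)-Y)e_0\|\lesssim\|\min(1,|hX|)u(t)\|+|h| .
\end{equation}

\smallskip
\noindent{\it Step 4: dephasing.} The first main term in \eqref{osc} is real and the second is purely imaginary. So their sum is at least as large as either of them. As $h\to0$, the norms $\|f(L)e_0\|$ and $\|Y'e_0\|$ tend to their values for the periodic operator $H(\theta)$. These are positive, by the choice of $I$ and because Bloch solutions inside a band have no zeros. For $|\tau|$ at most a small constant $\tau_0$, the second term therefore has norm $\gtrsim|\tau|$.

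For $|\tau|\ge\tau_0$ we need a bound on the spectral measure $\mu$ of $e_0$ for $L$. Let $E\in I$. Up to length $c/|h|$, the transfer matrices at $E$ are products of uniformly elliptic $q$-step matrices with bounded total variation, so they are bounded. For $C|h|\le\varepsilon\le c$, the transfer matrices at $E+\ii\varepsilon$ are then bounded up to length $c/\varepsilon$. So $w=(L-E-\ii\varepsilon)^{-1}e_0$ satisfies $|w_0|^2\lesssim\varepsilon\|w\|^2=\Im w_0$. Thus $\Im w_0\lesssim1$, which gives
$$\mu([E-\varepsilon,E+\varepsilon])\lesssim\varepsilon .$$
Since $\Omega'\ne0$, the set $\{E\in I:\dist(\tau\Omega(E),2\pi\Z)<\kappa_1\}$ is covered by $O(|\tau|)$ intervals of length $O(\kappa_1/|\tau|)$. Its $\mu$-measure is $O(\kappa_1)$, provided that $th^2\le\kappa_1/C$. For a small fixed $\kappa_1$, this set carries at most half of $\int f^2d\mu$. The first term in \eqref{osc} then has norm $\gtrsim1$.

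In both cases the errors are absorbed if $|h|$, $1/t$ and $th^2$ are small enough. So \eqref{osc} and \eqref{pos} give
$$\|\min(1,|hX|)u(t)\|\gtrsim\min(1,|\tau|).$$
By \eqref{kernel}, the sites $|n|>Ct$ contribute only $O(|h|)$ to the left side. On the other sites $\min(1,|hn|)\lesssim\min(1,|\tau|)$. So a fixed amount of mass lies where $|hn|\gtrsim\min(1,|\tau|)$.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}

Start from any finite continued fraction. Consecutive denominators are coprime, so we can continue it with arbitrarily large partial quotients while keeping all further $q_j$ odd. Let $c_j$ be the constant of Lemma \ref{lem:II} for $b_j/q_j$ and $\kappa=2^{-j}$. Using Lemma \ref{lem:sudler}, choose each $q_{j+1}$ so large that
$$\log q_{j+1}\ge\max(q_j,1/c_j)$$
and that $b_{j+1}/q_{j+1}$ satisfies the hypothesis on $\Delta'(0)$ in Lemma \ref{lem:I}. The frequencies obtained in this way are dense. By the Borel--Cantelli lemma, for a.e.\ $\theta$ both Lemma \ref{lem:I} and Lemma \ref{lem:II} apply to all large $j$.

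Let $p\ge1$ and $q=q_j$, and put $t_j=q^{1+1/p}/\log q$. For $q^{1/2}\le t\le t_j$, apply Lemma \ref{lem:II} to the preceding convergent, for which $1/|h|\ge q$. For $t_j\le t\le q_{j+1}^{1/2}$, apply Lemma \ref{lem:I} with $\eta=1/(2p)$. With a constant $C_p$ depending only on $p$, we get
$$\lan u(t)\ran_p^2\ge(\log q)^{-C_p}\begin{cases}\min(t,q)^p,&q^{1/2}\le t\le t_j,\\[1mm] t^p/q,&t_j\le t\le q_{j+1}^{1/2}.\end{cases}$$
In the first range $q\ge t^{p/(p+1)}$, and in the second $q\le(t\log q)^{p/(p+1)}$. These ranges cover all large times. Hence $\lan u(t)\ran_p^2\ge t^{p^2/(p+1)-o(1)}$, that is, $\beta_u^-(p)\ge p/(p+1)$.\qed

\appendix

\section{Proofs of Lemmas \ref{lem:current} and \ref{lem:sudler}}\label{app}

\noindent{\bf Proof of Lemma \ref{lem:current}.}
The link between currents and square integrable conjugacies comes from Kotani theory \cite{DS}. That such a conjugacy excludes criticality is in essence due to Avila and Krikorian \cite{AK}. We give a direct argument.

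\smallskip
\noindent{\it Step 1.} We claim that there is no measurable $B:\T\to SL(2,\R)$ with $\|B\|\in L^2$ such that $B(\theta+\alpha)A_{E_0}(\theta)B(\theta)^{-1}\in SO(2,\R)$ a.e. Suppose that there is one. For real $a,b$ and $s\to0^+$,
$$A_{E_0+\ii sa}(\theta+\ii sb)=A_{E_0}(\theta)\Big(1+\ii s(a-bV'(\theta))\,\mathfrak n+O(s^2)\Big),\qquad\mathfrak n=\begin{pmatrix}0&0\\1&0\end{pmatrix}.$$
For a real matrix $Y$, put $\varpi(Y)=\frac12(Y_{21}-Y_{12})$. This number is invariant under conjugation by rotations, and $\log\|1+\ii sY\|=s|\varpi(Y)|+O(s^2)$. The function $w=\varpi(B\mathfrak nB^{-1})=\frac12(B_{12}^2+B_{22}^2)$ is positive and integrable. For fixed $n$ and a.e.\ $\theta$,
$$\frac1s\log\big\|B(\theta+n\alpha)A^{(n)}_{E_0+\ii sa}(\theta+\ii sb)B(\theta)^{-1}\big\|\longrightarrow\big|((a-bV')w)^{[n]}(\theta)\big| .$$
The left side lies between $0$ and $C\sum_{j<n}\|B(\theta+j\alpha)\|^2$. Subadditivity, dominated convergence and the ergodic theorem give
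$$\limsup_{s\to0^+}\frac{\gamma(E_0+\ii sa,sb)}s\le|aw_0-bw_1|,\qquad w_0=\int_\T w,\quad w_1=\int_\T V'w .$$
For $(a,b)=(w_1,w_0)$, comparison with \eqref{CT} forces $w_1=0$. Then $(a,b)=(0,1)$ gives $\omega(E_0)=0$, a contradiction.

\smallskip
\noindent{\it Step 2.} For a solution of $L_\theta\psi=E_0\psi$, the current $j(\psi)=\Im(\bar\psi_n\psi_{n+1})$ does not depend on $n$. We claim that for each $\kappa>0$ there is $R\geq3$ such that
\begin{equation}\label{dwell}
R\,|j(\psi)|\le\kappa\sum_{n=1}^R|\psi_n|^2\quad\text{for all $\theta\in\T$ and all solutions }\psi .
\end{equation}
Otherwise, for every large $R$ there are a phase $\theta$ and a solution with $j(\psi)=1$ and $\sum_1^R|\psi_n|^2\le R/\kappa$. Let $U_n=(\psi_n,\psi_{n-1})^{T}$. Choose $n_1\in[2,R/3]$ and $n_2\in[2R/3,R]$ with $|U_{n_1}|^2+|U_{n_2}|^2\le C/\kappa$. The positive semidefinite matrix measures
$$\frac1{n_2-n_1}\sum_{n_1\le n<n_2}U_nU_n^*\,\delta_{\theta+n\alpha}$$
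on $\T$ are bounded. Take a weak limit, and let $\mathsf M\in L^1$ be the density of its a.c.\ part. The boundary terms disappear in the limit, so
$$\mathsf M(\theta+\alpha)=A_{E_0}(\theta)\,\mathsf M(\theta)\,A_{E_0}(\theta)^T\quad\text{a.e.}$$
By unique ergodicity, $\Im\mathsf M_{12}=1$. So $\mathsf P=\Re\mathsf M$ satisfies the same equation, and $\det\mathsf P=\det\mathsf M+1\ge1$. Then $B=(\mathsf P/\sqrt{\det\mathsf P})^{-1/2}$ contradicts Step 1.

\smallskip
\noindent{\it Step 3.} Cover the bonds of $\Lambda$ by intervals $I\subset\Lambda$ of $R$ sites, with each site in at most three of them. On such an interval, let $\psi$ be the solution that agrees with $v$ at the first two sites. Then $\|v-\psi\|_I\le C_R\|(L_\Lambda-E_0)v\|_I$. By \eqref{dwell},
\begin{align*}
\sum_{n,n+1\in I}|\Im(\bar v_nv_{n+1})|&\le\kappa\|\psi\|_I^2+2\|\psi\|_I\|v-\psi\|_I+\|v-\psi\|_I^2\\
&\le4\kappa\|v\|_I^2+C_{R,\kappa}\|(L_\Lambda-E_0)v\|_I^2 .
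\end{align*}
Sum over the intervals and replace $\kappa$ by $\kappa/12$.\qed

\medskip
\noindent{\bf Proof of Lemma \ref{lem:sudler}.}
Let $s=(q-1)/2$ and $x_i=\log|\sin(\pi ib/q)|$, so that
$$\log P_l=2\sum_{i=1}^{2l}(-1)^{i+1}x_i .$$
From $x_{q-i}=x_i$ we get $P_{s-l}=P_l$. By \eqref{kras}, it is enough to show that $P_l\le C(q')/(l+1)$ for $l\le s/2$. In this range $i\le q/2$.

Split the sum according to the residue of $i$ modulo $q'$. Since $q'$ is odd, the signs alternate within each class. Recall that $b/q=b'/q'\pm1/(qq')$.

In a nonzero class, $ib/q$ moves monotonically modulo $1$ and stays within $1/(2q')$ of a fixed non-integer multiple of $1/q'$. Along the class, the size and the total variation of $x_i$ are therefore at most $C(q')$. The same is true of the alternating sum.

In the zero class, $i=jq'$ with $1\le j\le n:=\lfloor2l/q'\rfloor$. Here $x_i=\log\sin(\pi j/q)$ differs from $\log(j/q)$ by a bounded monotone sequence. Wallis' formula gives
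$$2\sum_{j=1}^n(-1)^{j+1}\log\frac jq\le-\log(n+1)+O(1).$$
For even $n$ this is an equality up to $O(1)$, and for odd $n$ the last term is negative. Adding the classes gives the required bound on $P_l$.\qed

\end{document}
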